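\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Remark}[Thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\wsconv}{\overline{\rm conv}^*}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title{A metric characterization of the Szlenk index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an ordinal index to every metric space. It comes from a derivation on pseudometrics which measures the cost of a detour through a continuously perturbed compact set. We prove that for every Banach space, and for each of its nonempty open subsets, this index equals the Szlenk index. A discrete version, which involves only finite subsets of a net, obeys a dichotomy. If the Szlenk index is at most $\omega$, it is equivalent to the convex Szlenk function. Otherwise the derivation never ends, and the net has an equivalent metric which is rough at large scales. We also characterize, by the existence of suitable equivalent metrics, the spaces that have an asymptotically uniformly smooth renorming with a prescribed modulus, the subspaces of $c_0$, and the separable spaces with Szlenk index at most $\omega^{\alpha+1}$.
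\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to compute the Szlenk index of a Banach space from its distance function alone. We begin with the linear definitions. Throughout, $X$ is a nonzero real Banach space and $B_X$ is its closed unit ball. For a weak$^*$-compact set $C\subset X^*$ and $\eps>0$, put
$$s_\eps(C)=\{\varphi\in C:\ {\rm diam}(C\cap V)\ge\eps\ \text{for every weak$^*$-neighborhood $V$ of $\varphi$}\}.$$
Iterating, with intersections at limit ordinals, we obtain sets $s_\eps^\beta(C)$. The least $\beta$ such that $s^\beta_\eps(B_{X^*})=\emptyset$ is denoted $Sz(X,\eps)$, with the value $\infty$ if there is none. The Szlenk index is $Sz(X)=\sup_{\eps>0}Sz(X,\eps)$. In the same way, let
$$A^0_\eps=B_{X^*},\qquad A^{\beta+1}_\eps=\wsconv\, s_\eps(A^\beta_\eps),\qquad A^\lambda_\eps=\bigcap_{\beta<\lambda}A^\beta_\eps\quad(\lambda\ \text{limit}).$$
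The least $\beta$ such that $A^\beta_\eps=\emptyset$ is denoted $Cz(X,\eps)$. We call $\eps\mapsto Cz(X,\eps)$ the convex Szlenk function. Its supremum $Cz(X)$ is the convex Szlenk index.

The index goes back to W.~Szlenk \cite{Szlenk}. It differs from $\infty$ exactly when $X$ is an Asplund space, and it is then a power of $\omega$ (see \cite{Survey}). The condition $Sz(X)\le\omega$ is equivalent to the existence of an equivalent asymptotically uniformly smooth norm \cite{KOS,Raja}. G.~Lancien, A.~Proch\'azka and M.~Raja \cite{LPR} extended this renorming theorem to separable spaces with $Sz(X)\le\omega^{\alpha+1}$, and proved that $Cz(X)=Sz(X)$ for separable $X$. R.~Causey \cite{Causey} removed separability from the last statement.

Much of the interest in these notions comes from nonlinear geometry. G.~Godefroy, N.~Kalton and G.~Lancien \cite{GKL0,GKL1} showed that Lipschitz isomorphisms preserve the class of subspaces of $c_0$. They also showed that uniform homeomorphisms preserve the condition $Sz(X)\le\omega$ and, up to equivalence, the convex Szlenk function of such spaces. At higher ordinals, Y.~Dutrieux \cite{Dutrieux} proved that the Szlenk index of a Lipschitz quotient of a space with separable dual is bounded by a universal function of the index of that space. Rigidity theorems of this kind ask for an explanation in terms of distances, as M.~Ribe's theorem did in the local theory. The resulting asymptotic counterpart of the Ribe program is surveyed in \cite{BL}. The question does not reduce to a linear one, since Lipschitz isomorphic separable Banach spaces need not be isomorphic \cite{OpenAI}.

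The metric characterizations known to us concern neighboring properties. Among separable reflexive spaces, F.~Baudier, N.~Kalton and G.~Lancien \cite{BKL} characterized the simultaneous conditions $Sz(X)\le \omega$ and $Sz(X^*)\le\omega$ by the non-embeddability of countably branching trees. Reflexive asymptotic-$c_0$ spaces are characterized by a concentration inequality in \cite{BLMS}. Tree and fragmentability indices are related to diamond graphs in \cite{BLP}. The Szlenk index itself cannot be described in this way. Indeed, $Sz(c_0)=\omega$, and $c_0$ contains a bi-Lipschitz copy of every separable metric space \cite{Aharoni}. So no bi-Lipschitz invariant property that passes to subsets can distinguish $c_0$ from a separable space of larger index. A characterization has to take into account how a set sits in the ambient space.

Our idea is to charge a path for a forced detour. A traveller going from $x$ to $y$ chooses a compact set $K$ and a number $t>0$. An opponent moves $K$ continuously, each point by at most $t$. The traveller must then pass through some point of the displaced set, and receives a refund $\eps t$. The cheapest way of travelling with such refunds defines a smaller pseudometric. We repeat the operation until some trip has negative cost. The number of steps is an ordinal $Mz(M,\eps)$, defined for any metric space $M$, and we put $Mz(M)=\sup_\eps Mz(M,\eps)$. Our main result (Theorem \ref{main}) is that
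$$Mz(X)=Sz(X)\quad\text{for every Banach space }X.$$
The same holds for each nonempty open subset of $X$. No separability or reflexivity is assumed, and the ordinals may be uncountable.

Our second result (Theorem \ref{nets}) concerns a net $N$ of $X$. Here the traveller chooses finite sets and large values of $t$, and the opponent uses Lipschitz maps. The resulting index $Mz_\infty(N,\eps)$ is finite for all $\eps$ if and only if $Sz(X)\le\omega$, and then
$$Cz(X,4\eps)\le Mz_\infty(N,\eps)\le Cz(X,\eps/12).$$
This gives a discrete metric formula for the invariant of \cite{GKL1}. In the remaining case the derivation never ends. Call a metric rough if the opponent can always lengthen the trip by a fixed multiple of $t$. We obtain the following parallel statements.
\begin{itemize}
\item[--] $X$ fails to be Asplund if and only if it has an equivalent rough metric.
\item[--] $Sz(X)>\omega$ if and only if a net of $X$ has an equivalent metric which is rough at large scales.
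\end{itemize}
The first is a metric form of the classical theorem on rough norms (see \cite{LW,DGZ}). The second says that $Sz(X)\le\omega$ is exactly the large scale version of the Asplund property. This agrees with Ribe's example \cite{Ribe} of a reflexive space uniformly homeomorphic to a space containing $\ell_1$.

Two tools come from earlier work. Lemma \ref{brouwer} is the fixed point argument behind the Gorelik principle \cite{Gorelik,JLS,GKL0}. The use of weak$^*$-convergent functionals in Lemma \ref{gain}, and the dual norm in Proposition \ref{modulus}, follow \cite{GKL0,GKL1}. What is new is the intrinsic derivation, its identification at every ordinal, and the large scale dichotomy.

The metric derivations are defined in section \ref{detours}. In section \ref{seminorms} we study a derivation on seminorms and bound its length. The main point there is Proposition \ref{transfinite}. Section \ref{szlenk} contains the proof of the main theorem, and section \ref{large} deals with nets. In section \ref{remetric} we give metric versions of the renorming theorems, including that of \cite{LPR}.

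\section{Detours and associated derivations}\label{detours}

In this section $(M,d)$ is a nonempty metric space. Two metrics on a set are called \emph{equivalent} if the identity is bi-Lipschitz between them.

\begin{Def} A \emph{probe} is a pair $(K,t)$, where $K\subset M$ is nonempty and compact, $t>0$, and $\{z\in M:\ d(z,K)\le t\}$ is complete. A \emph{perturbation} of this probe is a continuous map $u:K\to M$ such that $d(u(k),k)\le t$ for all $k\in K$. If $\rho\le d$ is a pseudometric on $M$ and $x,y\in M$, we put
$$\Delta_\rho(x,y;K,t)=\sup_u\ \min_{k\in K}\big(\rho(x,u(k))+\rho(u(k),y)\big),$$
where $u$ ranges over the perturbations of $(K,t)$.
\end{Def}

The completeness condition is automatic when $M$ is complete. Its only role is to keep probes away from the boundary of an open set.

\begin{Def}\label{derivation} Let $\eps>0$ and let $\rho\le d$ be a pseudometric. Consider the pseudometrics $\sigma\le\rho$ such that
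\begin{equation}\label{constraint}
\sigma(x,y)\le\Delta_\rho(x,y;K,t)-\eps t\quad\text{for all }x,y\in M\text{ and all probes }(K,t).
\end{equation}
If there is one, their pointwise supremum is the largest one, and we denote it by $\rho'$. If there is none, that is, if the right hand side of \eqref{constraint} takes a negative value, we let $\rho'$ be the constant $-\infty$. We also agree that $(-\infty)'=-\infty$. Define
$$\rho^0_\eps=\rho,\qquad \rho^{\beta+1}_\eps=(\rho^\beta_\eps)',\qquad \rho^\lambda_\eps=\inf_{\beta<\lambda}\rho^\beta_\eps\quad(\lambda\text{ limit}).$$
We denote by $Mz(M,\eps)$ the least $\beta$ such that $d^\beta_\eps=-\infty$, and set $Mz(M,\eps)=\infty$ if there is none. The \emph{metric Szlenk index} of $M$ is $Mz(M)=\sup_{\eps>0}Mz(M,\eps)$.
\end{Def}

Each $\rho^\beta_\eps$ is either a pseudometric or the constant $-\infty$. The derivation is monotone: $\sigma\le\rho$ implies $\sigma'\le\rho'$.

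We now describe the discrete version.

\begin{Def} Let $L\ge1$. An \emph{$L$-probe} is a pair $(K,t)$, where $K\subset M$ is nonempty and finite and $t\ge L$. Its perturbations are the $L$-Lipschitz maps $u:K\to M$ such that $d(u(k),k)\le t$ for all $k\in K$. Using these in the two definitions above, we obtain $\Delta^L_\rho$, the functions $d^\beta_{\eps,L}$ and the index $Mz_L(M,\eps)$. We put
$$Mz_\infty(M,\eps)=\sup_{L\ge1}Mz_L(M,\eps).$$
\end{Def}

Raising the lower bound for $t$ removes constraints from \eqref{constraint}, and raising the Lipschitz constant weakens them. So $Mz_L(M,\eps)$ is nondecreasing in $L$. In particular, $Mz_\infty(M,\eps)=\infty$ if and only if $Mz_L(M,\eps)=\infty$ for some $L$.

\begin{Lem}\label{invariance} If there is a bi-Lipschitz bijection of distortion at most $D$ between $M$ and $M'$, then for every $\eps>0$,
$$Mz(M,D\eps)\le Mz(M',\eps)\quad\text{and}\quad Mz_\infty(M,D\eps)\le Mz_\infty(M',\eps).$$
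\end{Lem}

\begin{proof} Multiplying a metric by a constant does not change $Mz$. In the discrete case it only changes the lower bound for $t$, so it does not change $Mz_\infty$. We may therefore assume that $M'=(M,e)$ with $d\le e\le Dd$.

Let $(K,t)$ be a probe for $e$. Then $(K,t/D)$ is a probe for $d$, and each of its perturbations is a perturbation of $(K,t)$ for $e$. Suppose that $\rho\le d$ and $\sigma\le e$ are pseudometrics with $\rho\le\sigma$. Computing the left side for $d$ and the right side for $e$, we get
$$\Delta_\rho(x,y;K,t/D)-D\eps\,\frac tD\le\Delta_\sigma(x,y;K,t)-\eps t.$$
By transfinite induction, $d^\beta_{D\eps}\le e^\beta_\eps$ for all $\beta$. This is the first inequality.

If $(K,t)$ is a $DL$-probe for $e$, then $(K,t/D)$ is an $L$-probe for $d$. Moreover, a map which is $L$-Lipschitz for $d$ is $DL$-Lipschitz for $e$. The same argument gives $Mz_L(M,D\eps)\le Mz_{DL}(M',\eps)$.
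\end{proof}

\begin{Def} The metric $d$ is \emph{rough} if there is $\eps>0$ such that
$$\Delta_d(x,y;K,t)\ge d(x,y)+\eps t$$
for all $x,y\in M$ and all probes $(K,t)$. It is \emph{rough at large scales} if there are $\eps>0$ and $L\ge1$ such that the same inequality holds for $\Delta_d^L$ and all $L$-probes.
\end{Def}

\begin{Prop}\label{rough} The space $M$ has an equivalent rough metric if and only if $Mz(M)=\infty$. It has an equivalent metric which is rough at large scales if and only if $Mz_\infty(M,\eps)=\infty$ for some $\eps>0$.
\end{Prop}

\begin{proof} A rough metric is its own derivative for some $\eps$, so its index is $\infty$. By Lemma \ref{invariance}, so is the index of any equivalent metric.

Conversely, assume that $Mz(M,\eps)=\infty$. The decreasing family $(d^\beta_\eps)_\beta$ is eventually constant, which gives a pseudometric $\rho\le d$ with $\rho'=\rho$. Put $e=d+\rho$, so that $d\le e\le2d$. For all $x,y,z$ we have
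$$e(x,z)+e(z,y)\ge d(x,y)+\rho(x,z)+\rho(z,y).$$
If $(K,t)$ is a probe for $e$, we use the perturbations of the probe $(K,t/2)$ for $d$. They give
$$\Delta_e(x,y;K,t)\ge d(x,y)+\rho(x,y)+\eps t/2.$$
Thus $e$ is rough. The second statement is proved in the same way, with $L$ for $d$ and $2L$ for $e$.
\end{proof}

\section{A derivation on seminorms}\label{seminorms}

Let $\cZ$ be the family of closed subspaces of finite codimension in $X$, directed by reverse inclusion. For $F:X\to[-\infty,\infty)$ and $t>0$, put
$$P_tF(v)=\inf_{Z\in\cZ}\ \sup_{w\in B_Z}F(v+tw).$$
The operation $P_t$ is monotone and commutes with the addition of constants. Since $\cZ$ is stable under finite intersections, it also commutes with finite maxima.

The support function of a weak$^*$-compact set $C\subset X^*$ is $h_C(v)=\sup_{\varphi\in C}\varphi(v)$, with $h_\emptyset=-\infty$. By compactness, the support function of the intersection of a decreasing family is the pointwise infimum of the support functions.

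\begin{Def} For $\eps>0$ we define functions on $X$ by
$$p^0_\eps=\|\cdot\|,\qquad p^{\beta+1}_\eps=\inf_{t>0}\big(P_tp^\beta_\eps-\eps t\big),\qquad p^\lambda_\eps=\inf_{\beta<\lambda}p^\beta_\eps\quad(\lambda\text{ limit}).$$
\end{Def}

\begin{Lem}\label{seminorm} The family $(p^\beta_\eps)_\beta$ is decreasing, and each of its members is either a seminorm or the constant $-\infty$.
\end{Lem}

\begin{proof} Only the successor step needs a proof. Let $p\le\|\cdot\|$ be a seminorm and put $q=\inf_{t>0}(P_tp-\eps t)$. The function $(v,t)\mapsto P_tp(v)$ is subadditive, positively homogeneous and even in $v$. Hence, with $c=P_1p(0)$,
$$ct\le P_tp(v)\le p(v)+ct.$$
If $c<\eps$, then $q=-\infty$. If $c\ge\eps$, then $0\le q\le p$, and $q$ is subadditive, positively homogeneous and even.
\end{proof}

\begin{Lem}\label{onestep} Let $C\subset B_{X^*}$ be weak$^*$-compact and let $\eta,t>0$. Then
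$$P_th_C\le\max\big(h_C+\eta t,\ h_{s_\eta(C)}+t\big).$$
\end{Lem}

\begin{proof} Fix $v\in X$ and a real number $a>h_{s_\eta(C)}(v)$. The set $S=\{\psi\in C:\ \psi(v)\ge a\}$ is weak$^*$-compact and disjoint from $s_\eta(C)$. So it is covered by finitely many nonempty sets of diameter less than $\eta$. Pick a functional in each of them, and let $Z$ be the intersection of their kernels. Let $w\in B_Z$. If $\psi\in S$, then $\psi(v+tw)\le h_C(v)+\eta t$. If $\psi\in C\setminus S$, then $\psi(v+tw)\le a+t$. We conclude by letting $a$ decrease to $h_{s_\eta(C)}(v)$.
\end{proof}

The next proposition says that the same estimate holds for a block of $\omega^\alpha$ steps, with no loss in the constants. The averaging in its proof is related to the computation of the Szlenk index of $C(K)$ spaces in \cite{HL} and to the special convex combinations of \cite{Causey}.

\begin{Prop}\label{transfinite} Let $\eps>0$, $0<\eta\le1$, $t>0$, and let $\alpha,\beta$ be ordinals. Let $C_1,\dots,C_n$ be weak$^*$-compact subsets of $B_{X^*}$ and $c_1,\dots,c_n$ be real numbers such that
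$$p^\beta_\eps\le\max_{j\le n}\,(h_{C_j}+c_j).$$
Then
$$p^{\beta+\omega^\alpha}_\eps\le\max_{j\le n}\,\max\big(h_{C_j}+c_j+\eta t,\ h_{s_\eta^{\omega^\alpha}(C_j)}+c_j+t\big)-\eps t.$$
\end{Prop}

\begin{proof} We argue by induction on $\alpha$, for all the other data at once. The case $\alpha=0$ follows from Lemma \ref{onestep}, because $p^{\beta+1}_\eps\le P_tp^\beta_\eps-\eps t$ and $P_t$ commutes with finite maxima. If $\alpha$ is a limit ordinal, we apply the statement for $\gamma<\alpha$. We then use that $p_\eps^{\beta+\omega^\alpha}\le p_\eps^{\beta+\omega^\gamma}$ and that the sets $s_\eta^{\omega^\gamma}(C_j)$ decrease to $s_\eta^{\omega^\alpha}(C_j)$.

Assume now that the statement holds for $\alpha$. Put $C_{j,k}=s_\eta^{\omega^\alpha\cdot k}(C_j)$. Fix integers $m,N\ge1$ and let $\tau=t/N$. For $i\ge0$, set
$$a_k(i)=(k+i\eta)\tau\quad(0\le k<m),\qquad a_m(i)=(m+i)\tau.$$
We claim that for $0\le i\le N$,
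\begin{equation}\label{blocks}
p_\eps^{\beta+\omega^\alpha\cdot i}\le\max_{j\le n}\ \max_{0\le k\le m}\big(h_{C_{j,k}}+c_j+a_k(i)\big)-i\eps\tau.
\end{equation}
For $i=0$ this is true because $a_0(0)=0$. Suppose that it holds for $i$. Apply the statement for $\alpha$ to the finite family $(C_{j,k})$, with $\tau$ in place of $t$. Apart from the subtraction of $\eps\tau$, the term $h_{C_{j,k}}+a_k(i)$ is replaced by the two terms
$$h_{C_{j,k}}+a_k(i)+\eta\tau\qquad\text{and}\qquad h_{C_{j,k+1}}+a_k(i)+\tau.$$
Since $\eta\le1$, we have $a_k(i)+\eta\tau\le a_k(i+1)$ for $k\le m$, and $a_k(i)+\tau\le a_{k+1}(i+1)$ for $k<m$. For $k=m$, the second term is at most $h_{C_{j,m}}+a_m(i+1)$. This proves \eqref{blocks} for $i+1$.

Taking $i=N$ and using $C_{j,k}\subset C_j$, we obtain
$$p_\eps^{\beta+\omega^{\alpha+1}}\le\max_{j\le n}\,\max\big(h_{C_j}+c_j+\eta t,\ h_{C_{j,m}}+c_j+t\big)+\frac{mt}N-\eps t.$$
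Let $N\to\infty$ and then $m\to\infty$. As $\bigcap_mC_{j,m}=s_\eta^{\omega^{\alpha+1}}(C_j)$, this is the statement for $\alpha+1$.
\end{proof}

\begin{Cor}\label{extinction} If $Sz(X)\le\omega^\alpha$, then $p_\eps^{\omega^\alpha}=-\infty$ for every $\eps>0$.
\end{Cor}

\begin{proof} Apply Proposition \ref{transfinite} with $\beta=0$, $n=1$, $C_1=B_{X^*}$, $c_1=0$, $t=1$ and $\eta=\min(1,\eps/2)$. Since $s_\eta^{\omega^\alpha}(B_{X^*})=\emptyset$, we get $p_\eps^{\omega^\alpha}(0)\le\eta-\eps<0$. So $p_\eps^{\omega^\alpha}$ is not a seminorm.
\end{proof}

For finite indices, convexity gives a sharper bound. It is a form of the relation between the convex Szlenk function and asymptotic smoothness found in \cite{GKL1}.

\begin{Prop}\label{finite} If $Cz(X,\eta)=n<\omega$, then $p^n_{2\eta}=-\infty$.
\end{Prop}

\begin{proof} Write $A_j=A^j_\eta$. Fix $j<n$ and $\psi\in A_j$, and let $k$ be the largest integer such that $\psi\in A_{j+k}$. We first show that $\psi$ has a weak$^*$-neighborhood $V_\psi$ such that
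\begin{equation}\label{oscillation}
\|\chi-\psi\|<(k+1)\eta\quad\text{for all }\chi\in A_j\cap V_\psi.
\end{equation}
Otherwise, with $r=k+1$, there is a net $(\chi_i)$ in $A_j$ which is weak$^*$-convergent to $\psi$ and satisfies $\|\chi_i-\psi\|\ge r\eta$. Let
$$E_l=\frac lr\,\psi+\Big(1-\frac lr\Big)A_j\qquad(0\le l\le r).$$
We have $E_0=A_j$. Suppose that $l<r$ and $E_l\subset A_{j+l}$, and let $\theta\in E_{l+1}$. By the convexity of $A_j$, the point $\theta$ and the points $\theta+(\chi_i-\psi)/r$ belong to $E_l$. The latter are weak$^*$-convergent to $\theta$ and at distance at least $\eta$ from it. Hence $\theta\in s_\eta(A_{j+l})\subset A_{j+l+1}$. By induction $\psi\in E_r\subset A_{j+k+1}$, a contradiction.

Now fix $v\in X$ and $\delta>0$. Shrink each $V_\psi$ so that $\chi(v)<\psi(v)+\delta$ on it. Cover $A_j$ by finitely many of the $V_\psi$, and let $Z$ be the intersection of the kernels of the corresponding $\psi$. If $w\in B_Z$ and $\chi\in A_j\cap V_\psi$ for one of these $\psi$, then \eqref{oscillation} gives $\chi(v+w)\le h_{A_{j+k}}(v)+\delta+(k+1)\eta$. Therefore
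$$P_1h_{A_j}\le\max_{0\le k<n-j}\big(h_{A_{j+k}}+(k+1)\eta\big).$$
So the function $F=\max_{j<n}(h_{A_j}+j\eta)$ satisfies $P_1F\le F+\eta$. Since $p^0_{2\eta}\le F$, we get $p^i_{2\eta}\le F-i\eta$ for all $i<\omega$. In particular, $p^n_{2\eta}(0)\le(n-1)\eta-n\eta<0$.
\end{proof}

\section{Application to the Szlenk index}\label{szlenk}

We now compare the metric derivation with the linear ones. The first lemma provides good probes for the traveller, and the second provides good perturbations for the opponent.

\begin{Lem}\label{brouwer} Let $Z\in\cZ$, $m\in X$ and $t>0$. There is a nonempty compact set $K\subset m+2tB_X$ with the following property. If $u:K\to X$ is continuous and $\|u(k)-k\|\le t$ for all $k\in K$, then $u(K)$ meets $m+3tB_Z$.
\end{Lem}

\begin{proof} Let $Q:X\to E=X/Z$ be the quotient map. By the Bartle--Graves theorem (see \cite{BenLin}), there is a continuous map $s:E\to X$ such that $Qs(e)=e$ and $\|s(e)\|\le2\|e\|$ for all $e$. Put $k(e)=m+s(e)$ and $K=\{k(e):\ e\in tB_E\}$. Given $u$, the map
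$$e\longmapsto Q\big(k(e)-u(k(e))\big)=e-Q\big(u(k(e))-m\big)$$
is continuous from the finite dimensional ball $tB_E$ into itself. By Brouwer's theorem it has a fixed point $e$. Then $u(k(e))-m$ belongs to $Z$ and has norm at most $3t$.
\end{proof}

\begin{Lem}\label{gain} Let $C\subset B_{X^*}$ be weak$^*$-compact, $\eta>0$ and $\varphi\in s_\eta(C)$. Let $K\subset X$ be compact, $x,y\in X$ and $\delta>0$. There is $w\in B_X$ such that, for all $k\in K$, $t>0$ and $z\in X$,
$$h_C(z-x)+h_C(y-z)\ge\varphi(y-x)+\Big(\frac\eta2-\delta\Big)t-\delta-2\|z-k-tw\|.$$
\end{Lem}

\begin{proof} Since $C$ is bounded and $K$ is compact, the set of all $\psi\in C$ such that $|(\psi-\varphi)(k-x)|<\delta$ for every $k\in K$ is a weak$^*$-neighborhood of $\varphi$ in $C$. Its diameter is at least $\eta$, so it contains some $\psi$ with $\|\psi-\varphi\|>\eta/2-\delta$. Choose $w\in B_X$ with $(\psi-\varphi)(w)>\eta/2-\delta$. Then
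$$h_C(z-x)+h_C(y-z)\ge\psi(z-x)+\varphi(y-z)=\varphi(y-x)+(\psi-\varphi)(z-x).$$
It remains to write $z-x=(k-x)+tw+(z-k-tw)$ and to use $\|\psi-\varphi\|\le2$.
\end{proof}

In the rest of this section, $U$ is a nonempty open subset of $X$ and $d$ is the norm distance on $U$. Let $K\subset U$ be nonempty and compact. Then $(K,t)$ is a probe in $U$ if and only if $K+tB_X\subset U$. Indeed, $K+tB_X$ is closed in $X$, which gives one implication. Conversely, if $(K,t)$ is a probe and $k\in K$, then $U\cap(k+tB_X)$ is nonempty, open and closed in the connected set $k+tB_X$.

\begin{Prop}\label{lower} For all $\eps>0$, all ordinals $\beta$ and all $x,y\in U$,
$$d^\beta_\eps(x,y)\ge h_{A^\beta_{2\eps}}(y-x).$$
\end{Prop}

\begin{proof} Write $A_\beta=A^\beta_{2\eps}$. These sets are symmetric, so $h_{A_\beta}$ is a seminorm when $A_\beta\ne\emptyset$. The inequality is an equality for $\beta=0$, and it passes to limit ordinals. Assume that it holds for $\beta$ and that $A_{\beta+1}\neq\emptyset$. Then $\rho=d^\beta_\eps$ is a pseudometric.

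Let $(K,t)$ be a probe, $x,y\in U$ and $\varphi\in s_{2\eps}(A_\beta)$. For $w$ as in Lemma \ref{gain}, the translation $u(k)=k+tw$ is a perturbation of $(K,t)$. Letting $\delta\to0$ and taking the supremum over $\varphi$, we get
$$\Delta_\rho(x,y;K,t)\ge h_{A_{\beta+1}}(y-x)+\eps t.$$
Thus the pseudometric $h_{A_{\beta+1}}(y-x)$, which is at most $\rho$, satisfies \eqref{constraint}. It is therefore at most $\rho'$.
\end{proof}

\begin{Prop}\label{upper} For all $\eps>0$, all ordinals $\beta$ and all $x,y\in U$ such that the segment $[x,y]$ is contained in $U$,
$$d^\beta_\eps(x,y)\le p^\beta_{\eps/6}(y-x).$$
\end{Prop}

\begin{proof} Again only the successor step needs a proof. Assume the inequality for $\beta$. We may suppose that $\rho=d^\beta_\eps$ and $\rho'$ are pseudometrics, since otherwise $\rho'=-\infty$. Then $p=p^\beta_{\eps/6}$ is a seminorm.

Put $v=y-x$, and fix $\tau>0$ and $Z\in\cZ$. Choose an integer $n\ge1$ so large that, with $t=\tau/(6n)$, the convex set $[x,y]+3tB_X$ is contained in $U$. Let $x_i=x+(i/n)v$ and let $m_i$ be the midpoint of $[x_{i-1},x_i]$, for $1\le i\le n$. Let $K_i$ be given by Lemma \ref{brouwer} for $Z$, $m_i$ and $t$. Then $(K_i,t)$ is a probe in $U$.

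The range of each perturbation of $(K_i,t)$ contains a point $z=m_i+3tw$ with $w\in B_Z$. The segments $[x_{i-1},z]$ and $[z,x_i]$ lie in $U$. So
\begin{align*}
\rho(x_{i-1},z)+\rho(z,x_i)&\le p\Big(\frac v{2n}+3tw\Big)+p\Big(\frac v{2n}-3tw\Big)\\
&\le\frac1n\,\sup_{w'\in B_Z}p(v+\tau w').
\end{align*}
By \eqref{constraint} and the triangle inequality,
$$\rho'(x,y)\le\sum_{i=1}^n\big(\Delta_\rho(x_{i-1},x_i;K_i,t)-\eps t\big)\le\sup_{w'\in B_Z}p(v+\tau w')-\frac\eps6\,\tau.$$
Taking the infimum over $Z$ and $\tau$ completes the proof.
\end{proof}

We can now prove our main result.

\begin{Thm}\label{main} Let $X$ be a Banach space and let $U$ be a nonempty open subset of $X$. Then
$$Mz(U)=Mz(X)=Sz(X).$$
Moreover, $Cz(X,2\eps)\le Mz(U,\eps)$ for every $\eps>0$, and $Mz(U,\eps)\le Cz(X,\eps/12)$ whenever $Cz(X,\eps/12)<\omega$.
\end{Thm}

\begin{proof} By Proposition \ref{lower}, $d^\beta_\eps$ is a pseudometric as long as $A^\beta_{2\eps}\ne\emptyset$. Hence
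$$Sz(X,2\eps)\le Cz(X,2\eps)\le Mz(U,\eps),$$
and $Sz(X)\le Mz(U)$. For the reverse inequality we may assume that $Sz(X)=\omega^\alpha$. By Corollary \ref{extinction} and Proposition \ref{upper}, applied with $x=y$, we have $d^{\omega^\alpha}_\eps=-\infty$ for every $\eps>0$. So $Mz(U)\le\omega^\alpha$. This applies in particular to $U=X$. The last assertion follows in the same way from Proposition \ref{finite} with $\eta=\eps/12$.
\end{proof}

\begin{Cor}\label{consequences} Let $X$ and $Y$ be Banach spaces.

\smallskip
(1) $X$ is an Asplund space if and only if no equivalent metric on $X$ is rough.

\smallskip
(2) If a nonempty open subset of $X$ is bi-Lipschitz equivalent to an open subset of $Y$, then $Sz(X)=Sz(Y)$.
\end{Cor}

\begin{proof} Combine Theorem \ref{main} with Proposition \ref{rough} and Lemma \ref{invariance}.
\end{proof}

\begin{Remark}\label{CzSz} The proof of Theorem \ref{main} shows that
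$$Sz(X)\le Cz(X)\le Mz(X)\le Sz(X).$$
So it gives another proof of the equality $Cz(X)=Sz(X)$ of \cite{LPR,Causey}, which we have not used. By compactness, $Cz(X,\eps)$ is never a limit ordinal. Thus $Sz(X)\le\omega$ implies that $Cz(X,\eps)<\omega$ for all $\eps>0$.
\end{Remark}

\section{Nets and spaces with Szlenk index $\omega$}\label{large}

In this section $N$ is a net of $X$. This means that there are $a,b>0$ such that distinct points of $N$ are at distance at least $a$, and every point of $X$ is at distance at most $b$ from some point of $N$. We denote by $d$ the norm distance on $N$. We identify a seminorm $h$ with the pseudometric $(x,y)\mapsto h(y-x)$.

\begin{Lem}\label{netgain} Let $\eta>0$ and $L\ge\max(1+2b/a,\ 2b+8b/\eta)$. Let $\beta$ be an ordinal such that $A^{\beta+1}_\eta\neq\emptyset$, and put $h=h_{A^\beta_\eta}$. Then, for all $x,y\in N$ and all $L$-probes $(K,t)$,
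$$\Delta^L_h(x,y;K,t)\ge h_{A^{\beta+1}_\eta}(y-x)+\frac\eta4\,t.$$
Consequently, $Cz(X,4\eps)\le Mz_\infty(N,\eps)$ for every $\eps>0$.
\end{Lem}

\begin{proof} Let $\varphi\in s_\eta(A^\beta_\eta)$ and $\delta>0$, and let $w$ be given by Lemma \ref{gain}. For $k\in K$, choose $u(k)\in N$ within distance $b$ of $k+(t-b)w$. Then $\|u(k)-k\|\le t$. For distinct $k,k'\in K$,
$$\|u(k)-u(k')\|\le\|k-k'\|+2b\le L\|k-k'\|.$$
So $u$ is a perturbation of $(K,t)$. Apply Lemma \ref{gain} with $t-b$ and $z=u(k)$, and let $\delta\to0$. Since $t\ge2b+8b/\eta$, we obtain
$$\Delta^L_h(x,y;K,t)\ge\varphi(y-x)+\frac\eta2(t-b)-2b\ge\varphi(y-x)+\frac\eta4\,t.$$
Taking the supremum over $\varphi$ gives the first assertion. With $\eta=4\eps$, the induction of Proposition \ref{lower} now gives $d^\beta_{\eps,L}\ge h_{A^\beta_{4\eps}}$ for all $\beta$. This proves the second.
\end{proof}

In the other direction, passing to a net produces additive errors. They remain bounded during finitely many steps.

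\begin{Prop}\label{netupper} Let $\eps>0$, $L\ge1$ and $j<\omega$. There is a constant $c_j\ge0$ such that
$$d^j_{\eps,L}(x,y)\le p^j_{\eps/6}(y-x)+c_j\quad\text{for all }x,y\in N.$$
\end{Prop}

\begin{proof} We take $c_0=0$. Assume the statement for $j$. As before, we may suppose that $\rho=d^j_{\eps,L}$ and $\rho'=d^{j+1}_{\eps,L}$ are pseudometrics, so that $p=p^j_{\eps/6}$ is a seminorm. Fix $x,y\in N$, $t\ge L$ and $Z\in\cZ$. Put $v=y-x$ and $m=(x+y)/2$.

Let $K_0\subset X$ be the compact set given by Lemma \ref{brouwer} for $Z$, $m$ and $t$. Choose a finite set $K\subset N$ such that the open balls of radius $b+1$ centered at the points of $K$ cover $K_0$. Let $(\lambda_k)_{k\in K}$ be a partition of unity on $K_0$ subordinate to these balls. If $u$ is a perturbation of the $L$-probe $(K,t)$, define
$$\bar u(z)=z+\sum_{k\in K}\lambda_k(z)\big(u(k)-k\big)\qquad(z\in K_0).$$
This map is continuous and moves each point by at most $t$. So there are $z\in K_0$ and $w\in B_Z$ such that $\bar u(z)=m+3tw$.

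Fix $k$ with $\lambda_k(z)>0$. Every $k'$ with $\lambda_{k'}(z)>0$ is within distance $2(b+1)$ of $k$, and $k'\mapsto u(k')-k'$ is $(L+1)$-Lipschitz. Hence
$$\|\bar u(z)-u(k)\|\le R:=(2L+3)(b+1).$$
Since $p\le\|\cdot\|$, it follows that
$$\rho(x,u(k))+\rho(u(k),y)\le p\Big(\frac v2+3tw\Big)+p\Big(\frac v2-3tw\Big)+2R+2c_j.$$
Therefore
$$\rho'(x,y)\le\inf_{t\ge L}\big(P_{6t}p(v)-\eps t\big)+2R+2c_j.$$
For $0<t<L$ we have $P_{6L}p(v)-\eps L\le P_{6t}p(v)-\eps t+6L$. So the infimum above is at most $p^{j+1}_{\eps/6}(v)+6L$, and we may take $c_{j+1}=2c_j+2R+6L$.
\end{proof}

This estimate cannot be continued past $\omega$. If the convex derived sets of all finite orders are nonempty, they can be combined into one metric in which the order grows with the distance.

\begin{Prop}\label{collapse} If $Sz(X)>\omega$, then $Mz_L(N,\eps)=\infty$ for some $\eps>0$ and $L\ge1$.
\end{Prop}

\begin{proof} There is $\eta>0$ such that $A^j_\eta\ne\emptyset$ for all $j<\omega$. Let $h_j$ be the support function of $A^j_\eta$, which is a seminorm. Define
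$$F(v)=\sup_{0\le j<\omega}\big(h_j(v)+\min(j,2\|v\|)\big)\qquad(v\in X).$$
This function is even and subadditive, and $2\|v\|\le F(v)\le3\|v\|$. The term $j=0$ equals $\|v\|$, so it can be omitted from the supremum. Thus $\rho(x,y)=F(y-x)/3$ is a metric on $N$, and $\rho\le d$.

Let $L\ge8/\eta$ be as in Lemma \ref{netgain}. Let $x,y\in N$, $v=y-x$ and $j\ge1$. For every $z$,
$$F(z-x)+F(y-z)\ge h_{j-1}(z-x)+h_{j-1}(y-z)+\min(j-1,2\|v\|).$$
By Lemma \ref{netgain}, every $L$-probe $(K,t)$ satisfies
$$3\Delta^L_\rho(x,y;K,t)\ge h_j(v)+\frac\eta4\,t+\min(j,2\|v\|)-1.$$
Take the supremum over $j\ge1$ and use $t\ge8/\eta$. We get
$$\Delta^L_\rho(x,y;K,t)\ge\rho(x,y)+\frac\eta{24}\,t.$$
So $\rho'=\rho$ for $\eps=\eta/24$. By monotonicity, $d^\beta_{\eps,L}\ge\rho$ for every ordinal $\beta$.
\end{proof}

\begin{Thm}\label{nets} Let $X$ be a Banach space and let $N$ be a net of $X$. The following assertions are equivalent.

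\smallskip
(i) $Sz(X)\le\omega$.

\smallskip
(ii) $Mz_\infty(N,\eps)<\omega$ for every $\eps>0$.

\smallskip
(iii) $Mz_\infty(N,\eps)\neq\infty$ for every $\eps>0$.

\smallskip
(iv) No equivalent metric on $N$ is rough at large scales.

\smallskip\noindent
When they hold, we have for every $\eps>0$
$$Cz(X,4\eps)\le Mz_\infty(N,\eps)\le Cz(X,\eps/12).$$
\end{Thm}

\begin{proof} Assume (i). By Remark \ref{CzSz}, $n=Cz(X,\eps/12)$ is finite. Propositions \ref{finite} and \ref{netupper} show that $d^n_{\eps,L}=-\infty$ for every $L$. This gives (ii) and the upper estimate. The lower estimate is in Lemma \ref{netgain}. Clearly (ii) implies (iii), and (iii) implies (i) by Proposition \ref{collapse}. Finally, (iii) and (iv) are equivalent by Proposition \ref{rough}.
\end{proof}

\begin{Remark} In particular, for $q\ge1$, an estimate $Cz(X,\eps)\le C\eps^{-q}$ on $(0,1)$ holds for some $C$ if and only if an estimate of the same form holds for $Mz_\infty(N,\eps)$. Together with Lemma \ref{invariance}, this recovers the invariance of the convex Szlenk function under uniform homeomorphisms \cite{GKL1}, since uniformly homeomorphic spaces have bi-Lipschitz equivalent nets.
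\end{Remark}

\section{Equivalent metrics and asymptotic smoothness}\label{remetric}

Recall that the modulus of asymptotic uniform smoothness of $X$ is
$$\overline\rho_X(\tau)=\sup_{\|v\|=1}\ \inf_{Z\in\cZ}\ \sup_{w\in B_Z}\|v+\tau w\|-1\qquad(\tau>0).$$
The norm is asymptotically uniformly smooth if $\overline\rho_X(\tau)=o(\tau)$ as $\tau\to0$. Here is the metric counterpart.

\begin{Def} The \emph{detour modulus} of a complete metric space $(M,d)$ with at least two points is
$$\mu_M(\tau)=\sup_{x\ne y}\ \inf_K\ \frac{\Delta_d\big(x,y;K,\tau d(x,y)\big)}{d(x,y)}-1\qquad(\tau>0),$$
where $K$ ranges over the nonempty compact subsets of $M$.
\end{Def}

\begin{Prop}\label{modulus} We have $\mu_X(\tau)\le\overline\rho_X(6\tau)$ for all $\tau>0$. Conversely, suppose that $X$ is bi-Lipschitz equivalent, with distortion at most $D$, to a metric space $M$. Then $X$ has a $D$-equivalent norm $|\cdot|$ such that
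$$\overline\rho_{(X,|\cdot|)}(\tau)\le\mu_M(D\tau)\quad\text{for all }\tau>0.$$
\end{Prop}

\begin{proof} Let $v=y-x\neq0$, $Z\in\cZ$ and $t=\tau\|v\|$. Lemma \ref{brouwer}, applied at the midpoint of $[x,y]$, gives a compact set $K$ such that $\Delta_d(x,y;K,t)\le\sup_{w\in B_Z}\|v+6tw\|$. The first assertion follows.

For the second, we may assume after rescaling that $M=(X,e)$, where $e(x,y)\le\|x-y\|\le De(x,y)$. Let
$$C=\{\varphi\in X^*:\ \varphi(y-x)\le e(x,y)\ \text{for all }x,y\in X\}.$$
This set is convex, symmetric and weak$^*$-closed, and $D^{-1}B_{X^*}\subset C\subset B_{X^*}$. So $|\cdot|=h_C$ is a norm with $|\cdot|\le\|\cdot\|\le D|\cdot|$. It is enough to show that $P_\theta h_C(v)\le1+\mu_M(\theta)$ whenever $|v|=1$ and $\theta>0$, where $P_\theta$ refers to the original norm.

Let $r<P_\theta h_C(v)$. For each $Z\in\cZ$, choose $w_Z\in B_Z$ and $\psi_Z\in C$ with $\psi_Z(v+\theta w_Z)>r$. The net $(w_Z)$ is weakly null. Passing to a subnet, we may assume that $(\psi_Z)$ is weak$^*$-convergent to some $\varphi\in C$, and that $\psi_Z(w_Z)$ tends to some real number $\eta$. Then
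$$\varphi(v)+\theta\eta\ge r\qquad\text{and}\qquad(\psi_Z-\varphi)(w_Z)\to\eta.$$
Let $x\ne y$, put $t=\theta e(x,y)$, and let $K$ be nonempty and compact. The map $k\mapsto k+tw_Z$ is a perturbation of $(K,t)$ in $M$, and
$$e(x,k+tw_Z)+e(k+tw_Z,y)\ge\varphi(y-x)+(\psi_Z-\varphi)(k-x+tw_Z).$$
The right hand side tends to $\varphi(y-x)+\eta t$, uniformly for $k\in K$. Hence $\Delta_e(x,y;K,t)\ge\varphi(y-x)+\eta t$. Taking the infimum over $K$, we find that
$$\varphi(y-x)\le\lambda\,e(x,y),\qquad\text{where }\lambda=1+\mu_M(\theta)-\theta\eta.$$
This holds for all $x\neq y$. Exchanging $x$ and $y$ shows that $\lambda\ge0$, and then $\varphi\in\lambda C$. So $\varphi(v)\le\lambda$, and $r\le1+\mu_M(\theta)$.
\end{proof}

\begin{Thm}\label{smooth} Let $X$ be a Banach space and $1<p<\infty$.

\smallskip
(1) $X$ has an equivalent asymptotically uniformly smooth norm if and only if it is bi-Lipschitz equivalent to a metric space $M$ with $\mu_M(\tau)=o(\tau)$ as $\tau\to0$.

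\smallskip
(2) $X$ has an equivalent norm whose modulus is $O(\tau^p)$ if and only if it is bi-Lipschitz equivalent to a metric space $M$ with $\mu_M(\tau)=O(\tau^p)$ as $\tau\to0$.

\smallskip
(3) If $X$ is separable, it is isomorphic to a subspace of $c_0$ if and only if it is bi-Lipschitz equivalent to a metric space $M$ with $\mu_M(\tau)=0$ for some $\tau>0$.
\end{Thm}

\begin{proof} Statements (1) and (2) are immediate from Proposition \ref{modulus}. For (3) we also use the following known result: a separable Banach space is isomorphic to a subspace of $c_0$ if and only if it has an equivalent norm whose modulus of asymptotic uniform smoothness vanishes at some $\tau>0$ \cite{GKL0,JLPS}.
\end{proof}

We finish with the higher ordinals. The renorming theorem of \cite{LPR} reads as follows. If $X$ is separable, $\alpha$ is countable and $Sz(X)\le\omega^{\alpha+1}$, then $X$ has an equivalent norm such that
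\begin{equation}\label{UKK}
\forall\eta>0\ \ \exists\delta\in(0,1)\qquad s_\eta^{\omega^\alpha}(B_{X^*})\subset(1-\delta)B_{X^*}.
\end{equation}

\begin{Thm}\label{higher} Let $X$ be a separable Banach space and let $\alpha$ be a countable ordinal. Then $Sz(X)\le\omega^{\alpha+1}$ if and only if $X$ is bi-Lipschitz equivalent to a metric space $(M,d)$ with the following property: for every $\eps>0$ there is $c\in(0,1)$ such that $d_\eps^{\omega^\alpha}\le c\,d$.
\end{Thm}

\begin{proof} Assume that $Sz(X)\le\omega^{\alpha+1}$, and equip $X$ with a norm satisfying \eqref{UKK}. We may assume that $\eps\le1$. Let $\delta$ correspond to $\eta=\eps/12$ in \eqref{UKK}. For $v\ne0$, Proposition \ref{transfinite} with $t=\delta\|v\|$ gives
$$p_{\eps/6}^{\omega^\alpha}(v)\le\max\big(\|v\|+\eta t,\ (1-\delta)\|v\|+t\big)-\frac\eps6\,t=\Big(1-\frac{\delta\eps}{12}\Big)\|v\|.$$
By Proposition \ref{upper}, the norm distance has the required property.

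Conversely, let $(M,d)$ have this property, and fix $\eps$ and $c$. If $0<\kappa\le1$ and $\sigma,\rho\le d$ are pseudometrics with $\sigma\le\kappa\rho$, then
$$\Delta_\sigma(x,y;K,t)-\eps t\le\kappa\big(\Delta_\rho(x,y;K,t)-\eps t\big),$$
so that $\sigma'\le\kappa\rho'$. By transfinite induction, $\sigma^\beta_\eps\le\kappa\rho^\beta_\eps$ for all $\beta$. It follows that $d_\eps^{\omega^\alpha\cdot k}\le c^kd$ for every integer $k\ge1$. Choose $k$ with $2c^k<\eps$. If $\sigma=d_\eps^{\omega^\alpha\cdot k}$ is a pseudometric, then $\Delta_\sigma(x,x;\{x\},1)\le2c^k<\eps$ for any $x\in M$, and so $\sigma'=-\infty$. In all cases
$$Mz(M,\eps)\le\omega^\alpha\cdot k+1<\omega^{\alpha+1}.$$
Lemma \ref{invariance} and Theorem \ref{main} now give $Sz(X)=Mz(M)\le\omega^{\alpha+1}$.
\end{proof}

\end{document}
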